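# The Rechester–Rosenbluth law for heat transport across random magnetic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study heat conduction in a random magnetic field when the ratio $\epsilon$ of the perpendicular to the parallel conductivity is small. Rechester and Rosenbluth predicted in 1978 that the effective transverse conductivity behaves like $2\lambda D/\log(1/\epsilon)$, where $D$ and $\lambda$ are the diffusion coefficient and the Lyapunov exponent of the field lines. We prove this formula, including its constant, for white-noise fields and for smooth fields with a finite correlation length. For turbulent power-law spectra we determine the conductivity up to constants, uniformly in $\epsilon$ and in the inner scale.

## 1. Introduction

We consider on $\mathbb R\times\mathbb R^2$ the anisotropic heat equation
$$
\partial_tT=\nabla_\parallel^2T+\epsilon\Delta T,\qquad \nabla_\parallel=\partial_z+b(z,x)\cdot\nabla. \tag{1.1}
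$$
Here $\nabla$ and $\Delta$ act on the transverse variable $x$, and the random field $b$ is divergence free and $2\pi$-periodic in $x$. This is the usual reduced model for the electron temperature of a collisional plasma in the magnetic field $(1,b)$. The parameter $\epsilon=\chi_\perp/\chi_\parallel$ is very small in applications.

Fix a unit vector $v\in\mathbb R^2$, and let $\|\cdot\|$ be the $L^2$ norm on $\mathbb T^2=\mathbb R^2/(2\pi\mathbb Z)^2$ with normalized measure. The effective conductivity in the direction $v$ is given by the cell formula
$$
\chi(\epsilon)=\lim_{H\to\infty}\frac1H\,\inf_T\int_0^H\big(\|\nabla_\parallel T\|^2+\epsilon\|\nabla T\|^2\big)\,dz, \tag{1.2}
$$
where $T-v\cdot x$ is periodic in $x$; see Section 2.1 for details. It is the mean heat flux produced by a unit mean temperature gradient.

The field lines solve $dx/dz=b(z,x)$, and we denote their flow by $\phi_z$. Their diffusion coefficient $D$ and Lyapunov exponent $\lambda$ are defined by
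$$
\mathbb E\,|v\cdot(\phi_n(x)-x)|^2=2Dn,\qquad \lambda=\lim_{n\to\infty}\frac1n\log|\nabla\phi_n(x)|.
$$
Rechester and Rosenbluth [RR] argued that a heat carrier follows one field line until exponential separation has amplified its perpendicular displacement, of order $\sqrt\epsilon$, to order one. This led them to the law
$$
\chi(\epsilon)\approx\frac D{L_\epsilon},\qquad L_\epsilon:=\frac1{2\lambda}\log\frac1\epsilon. \tag{1.3}
$$
Thus an arbitrarily weak perpendicular conductivity should produce transverse transport that is only logarithmically small. Our purpose is to prove (1.3).

The law (1.3) is a standard tool in fusion research and astrophysics; see [KP, KOK, Is, CC]. Narayan and Medvedev [NM] predicted that the logarithmic suppression disappears when the field is turbulent over a wide range of scales. These works rely on physical arguments or on simulations. Helander, Hudson and Paul [HHP] derived variational bounds from invariant and almost invariant structures of the field. Drivas, Ginsberg and Grayer [DGG] described the temperature rigorously for integrable and nearly integrable fields. We know of no earlier proof of (1.3), even up to a constant factor.

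Our method comes from the theory of mixing by transport noise. The mean energy spectrum of a transported scalar solves the master equation of a symmetric Markov chain on the Fourier lattice [Ga]. Luo, Tang and Zhao [LTZ] proved that the $\ell^p$ norms of the spectrum decay exponentially, by cutting the lattice into staircase orbits and applying a one-dimensional Hardy inequality on each. Weighted versions were developed by Rowan [Ro] and by Luo and Tang [LT] to prove anomalous regularization. Equation (1.1) does not have this structure: it is elliptic in $z$, and its solutions depend on the field in both directions. We show that $\chi$ is nevertheless determined by the lifetime of the same chain.

### 1.1 The formula for white-noise fields

We first treat the quasilinear model $b=\partial_zW$, where
$$
W(z,x)=\sum_{l\in\mathbb Z_0^2}\theta_l\,a_l\,e^{il\cdot x}\,W^l_z. \tag{1.4}
$$
Here $\mathbb Z_0^2=\mathbb Z^2\setminus\{0\}$, the $a_l$ are unit vectors orthogonal to $l$, and the $W^l$ are complex Brownian motions; see Section 2.2. We assume that $\theta_l=\theta_{-l}$, and that the support of $\theta$ is finite and spans $\mathbb R^2$. No isotropy is required.

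**Theorem 1.1.** *For the field (1.4) we have $\lambda>0$, and there is a constant $C$ such that, for all small $\epsilon$,*
$$
\frac D{L_\epsilon+C}\le\chi(\epsilon)\le\frac D{L_\epsilon}\Big(1+C\sqrt{\frac{\log L_\epsilon}{L_\epsilon}}\Big).
$$

The strategy is to regard $z$ as a time and to solve the advection–diffusion equation with diffusivity $\epsilon$ in both directions of $z$. The two solutions combine into a divergence-free heat flux. This gives $\chi\ge D/(1+\tau)$, where $\tau$ is the mean lifetime of the spectral chain killed at rate $2\epsilon|k|^2$. Averages of the same solutions over their starting points give a trial temperature, and hence an upper bound. The Hardy inequality shows that the chain leaves the low modes quickly. After that its modulus grows at rate $\lambda$, so the lifetime concentrates at $L_\epsilon$ and the two bounds meet.

### 1.2 Turbulent fields

Next we take a power-law spectrum with inner scale $1/N$:
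$$
A^{-1}|l|^{-2-2\alpha}\le\theta_l^2\le A|l|^{-2-2\alpha}\quad(1\le|l|\le N),\qquad\theta_l=0\quad(|l|>N). \tag{1.5}
$$

**Theorem 1.2.** *Assume (1.5) with $\alpha\in(1/2,1)$. There is $C=C(\alpha,A)$ such that, for all $N\ge1$ and $\epsilon\in(0,1]$,*
$$
\frac{C^{-1}}{1+N^{2\alpha-2}\log(1/\epsilon)}\le\chi(\epsilon)\le\frac{C}{1+N^{2\alpha-2}\log(1/\epsilon)}.
$$
*The lower bound holds for every $\alpha\in(0,1)$.*

So the conductivity is of order one as soon as $N^{2-2\alpha}\ge\log(1/\epsilon)$. This confirms the prediction of [NM] in the present model and locates the crossover to (1.3). The scaling $\ell_\parallel\sim\ell_\perp^{2/3}$ used in [NM] corresponds to $\alpha=2/3$.

### 1.3 Fields with a finite correlation length

The formula does not depend on the white-noise idealization. Let $b$ be divergence free, of zero mean in $x$, and bounded in $C^1(\mathbb T^2)$ by a deterministic constant. We call $b$ *renewing* if its restrictions to the slabs $n\le z<n+1$ are independent and identically distributed, with a law invariant under translations in $x$.

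**Theorem 1.3.** *Let $b$ be renewing. Suppose that $\lambda>0$ and that no line in $\mathbb R^2$ is almost surely invariant under $\nabla\phi_1(0)$. Then*
$$
\lim_{\epsilon\to0}\chi(\epsilon)\log\frac1\epsilon=2\lambda D.
$$

An example is given by alternating sine shears of any amplitude, with independent uniform phases and smooth switching in $z$. This field is $C^\infty$. The support of $\nabla\phi_1(0)$ generates $SL_2(\mathbb R)$, so $\lambda>0$ by Furstenberg's theorem [Fu].

All three theorems concern random fields with a periodic cross-section. They say nothing about deterministic fields with islands, or about the collisionless regime.

The paper is organized as follows. Section 2 defines the conductivity, introduces the spectral chain and proves the Hardy type inequality. Section 3 bounds $\chi$ from both sides in terms of the chain. Theorems 1.1, 1.2 and 1.3 are proved in Sections 4, 5 and 6.

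## 2. Preliminaries

### 2.1 Notation and the effective conductivity

We write $e_k=e^{ik\cdot x}$, $\hat u(k)=\langle u,e_k\rangle$, $l^\perp=(-l_2,l_1)$ and $k\wedge l=k^\perp\cdot l$.

The maps $\phi_z$, $z\in\mathbb R$, are area-preserving diffeomorphisms of $\mathbb R^2$ with $\phi_0=\mathrm{id}$ and $\phi_z-\mathrm{id}$ periodic. We differentiate along field lines by setting
$$
(\nabla_\parallel T)(z,\phi_z(y))=\partial_z\big[T(z,\phi_z(y))\big].
$$
This agrees with (1.1) for regular $b$, and it also makes sense pathwise for white noise. A function $T$ is *admissible* on an interval $I$ if
$$
T(z,\phi_z(y))-v\cdot y\in L^2(I;H^1(\mathbb T^2))\cap H^1(I;L^2(\mathbb T^2)).
$$

Let $\mathcal E_I$ be the infimum of $\int_I(\|\nabla_\parallel T\|^2+\epsilon\|\nabla T\|^2)\,dz$ over admissible $T$. It is measurable, since the space above is separable, and it depends only on the field in $I$. Restricting $T$ to subintervals shows that $\mathcal E_I$ is superadditive in $I$.

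We have $\mathbb E\mathcal E_{[0,H]}\le CH$ for $H\ge1$. For renewing fields take $T=v\cdot x$; for white noise see the proof of Proposition 3.2. By Kingman's subadditive ergodic theorem, the limit (1.2) exists almost surely, is deterministic, and equals $\lim H^{-1}\mathbb E\mathcal E_{[0,H]}$.

### 2.2 Choice of noise and the energy spectrum

In (1.4) we take $a_l=a_{-l}=\pm l^\perp/|l|$, and two-sided Brownian motions with $\overline{W^l}=W^{-l}$ and $d[W^l,W^{l'}]=2\delta_{l,-l'}\,dz$. The field lines solve the Stratonovich equation $d\phi_z=W(\circ dz,\phi_z)$. Thus $D=\sum_l\theta_l^2(a_l\cdot v)^2>0$. We set $\Lambda_r=\sum_l\theta_l^2|l|^r$.

Let $\mathcal A$ be a Fourier multiplier with symbol $m(k)$ equal to $0$, $M|k|$ or $\epsilon|k|^2$. For $n\in\mathbb Z$, let $T_n^\pm=v\cdot x-u_n^\pm$ solve
$$
\nabla_\parallel T_n^\pm=\pm\mathcal Au_n^\pm\quad\text{for }\pm(z-n)>0,\qquad u_n^\pm(n)=0. \tag{2.1}
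$$
For the plus sign, this is the equation
$$
du=-\mathcal Au\,dz-\circ\, dW\cdot\nabla u+v\cdot dW.
$$
The noise is smooth, and $\mathcal A\ge0$ commutes with derivatives. The standard energy estimates [RL] therefore give a unique solution, continuous in every Sobolev space, with locally bounded second moments. By the Itô–Wentzell formula [Ku], it satisfies (2.1) pathwise. The minus sign is the same problem for the reflected field, which has the same law.

Let $K_s$ be the Markov chain on $\mathbb Z_0^2$ with generator
$$
\mathcal Lf(k)=\sum_lq(k,l)\big(f(k+l)-f(k)\big),\qquad q(k,l)=2\theta_l^2(a_l\cdot k)^2,
$$
and initial law $p_0(k)=\theta_k^2(a_k\cdot v)^2/D$. Since $q(k,l)=q(k,-l)=q(k+l,-l)$, the operator $\mathcal L$ is symmetric, and
$$
\mathcal L|k|\le2\Lambda_1|k|^2,\qquad\mathcal L|k|^2\le2\Lambda_2|k|^2,\qquad\sum_k|k|^rp_0(k)\le\Lambda_r/D. \tag{2.2}
$$
Likewise $\mathcal L|k|^{2r}\le C_r|k|^{2r}$ for $r\in\mathbb N$. Hence the chain does not explode and has all moments. We kill it at rate $2m(K_s)$, call the killing time $\zeta$, and put $p_s(k)=\mathbb P(K_s=k,\ \zeta>s)$.

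**Lemma 2.1.** *Let $n\le j$ be integers and $u_n=u_n^+$.*

*(a) $u_n(z)$ has zero spatial mean and zero expectation, and depends only on the field between $n$ and $z$.*

*(b) $\mathbb E|\hat u_n(z,k)|^2$ is nonincreasing in $n$, and*
$$
2D\int_0^{j-n}p_s(k)\,ds\le\int_j^{j+1}\mathbb E|\hat u_n(z,k)|^2\,dz\le2D\int_0^{j+1-n}p_s(k)\,ds.
$$

*(c) $\mathbb E\|u_n(z)-u_j(z)\|^2\le2D(j-n)$ for $z\ge j$.*

*The reflected statements hold for $u_n^-$.*

*Proof.* In Itô form,
$$
d\hat u(k)=-\Big(m(k)+\tfrac12\sum_lq(k,l)\Big)\hat u(k)\,dz-i\sum_l\theta_l(a_l\cdot k)\hat u(k-l)\,dW^l+\theta_k(a_k\cdot v)\,dW^k.
$$
This gives (a). The term $l=k$ of the stochastic sum vanishes, so the two noise terms are orthogonal. Hence $Y(k)=\mathbb E|\hat u(k)|^2$ solves
$$
\partial_zY=\mathcal LY-2mY+2Dp_0.
$$
Solutions with finite moments are unique, because the $\ell^2$ norm of a difference is nonincreasing. Therefore $Y(z)=2D\int_0^{z-n}p_s\,ds$, which gives (b).

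For $z\ge j$, the difference $u_n-u_j$ solves the equation without source, so its norm is nonincreasing. Since $\mathbb E\|u_n(j)\|^2\le2D(j-n)$, we get (c). ∎

When $m=\epsilon|k|^2$, we have
$$
2\epsilon\int_0^t\sum_k|k|^2p_s(k)\,ds=\mathbb P(\zeta\le t),\qquad\tau:=\mathbb E\zeta=\int_0^\infty\sum_kp_s(k)\,ds\le\frac1{2\epsilon}. \tag{2.3}
$$

### 2.3 A discrete Hardy type inequality

The Dirichlet form of the chain is
$$
\mathcal Q(f)=\sum_l\frac{\theta_l^2}{|l|^2}\mathcal Q_l(f),\qquad\mathcal Q_l(f)=\sum_k(k\wedge l)^2\big(f(k+l)-f(k)\big)^2.
$$
We use the case $p=2$ of [LTZ, Lemma 2.6]: for real $g\in\ell^2(\mathbb N)$,
$$
\sum_{n\ge0}g_n^2\le8\sum_{n\ge0}(n+1)^2(g_{n+1}-g_n)^2. \tag{2.4}
$$
The next lemma adapts the orbit decomposition of [LTZ]. Weighted inequalities of the type (2.5) below first appeared in [Ro].

**Lemma 2.2.** *Let $l,l'\in\mathbb Z^2$ be linearly independent, and let $J=|l\wedge l'|$ and $0<\delta\le1$. For $k=sl+tl'$ put $[k]=\max(|s|,|t|)$. Then, for real $f\in\ell^2(\mathbb Z_0^2)$,*
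$$
\sum_{[k]\ge\delta}f(k)^2\le\frac{128}{\delta^2J^2}\big(\mathcal Q_l(f)+\mathcal Q_{l'}(f)\big).
$$

*Proof.* Since $\mathcal Q_{-l}=\mathcal Q_l$, it suffices to treat the sector $S=\{k\in\mathbb Z^2:s,t\ge0,\ [k]\ge\delta\}$ with constant $32$. The sector is a disjoint union of rays $k_n=k_0+n(l+l')$, $n\ge0$.

Consider a ray with $t_0\ge s_0$, so that $t_0\ge\delta$. Join $k_n$ to $k_{n+1}$ through $k_n+l$. The weights of the two edges are the squares of
$$
|k_n\wedge l|=J(t_0+n)\ge\delta J(n+1),\qquad|(k_n+l)\wedge l'|=J(s_0+n+1)\ge\delta J(n+1).
$$
If $s_0>t_0$, go through $k_n+l'$ instead. In both cases $(n+1)^2(f(k_{n+1})-f(k_n))^2$ is at most $2(\delta J)^{-2}$ times the sum of the two edge terms. Each edge is used at most twice. Apply (2.4) on every ray and sum. ∎

We need two consequences. First, take $l,l'$ in the support of $\theta$ and $\delta=1/J$. Since $Js$ and $Jt$ are integers, every $k\ne0$ satisfies $[k]\ge\delta$. Thus $\mathcal Q(f)\ge\gamma\|f\|_{\ell^2}^2$, where
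$$
\gamma=\tfrac1{128}\min\big(\theta_l^2|l|^{-2},\theta_{l'}^2|l'|^{-2}\big).
$$
Second, take $l'=l^\perp$ and $\delta=1/2$. Then $J=|l|^2$, and $|k|\ge|l|$ implies $[k]\ge\delta$. Summing over $l$ gives
$$
\sum_kw(k)f(k)^2\le1024\,\mathcal Q(f),\qquad w(k)=\sum_{|l|\le|k|}|l|^2\min(\theta_l^2,\theta_{l^\perp}^2). \tag{2.5}
$$
Since $\frac12\frac d{ds}\|p_s\|_{\ell^2}^2\le-\mathcal Q(p_s)$, the first consequence gives
$$
\|p_s\|_{\ell^2}\le e^{-\gamma s}. \tag{2.6}
$$
This holds for every $m\ge0$, and also when the chain starts from any fixed point.

## 3. Two bounds for the conductivity

This section uses only (2.1), (2.3) and Lemma 2.1. In Section 6 the two directions of $z$ will give different chains. In that case each of the quantities $\tau$, $I_1$, $I_2$ below denotes the larger of its two values.

### 3.1 A trial heat flux

Pairing an advection–diffusion problem with its reversal is a familiar device in homogenization [FP]. Here it produces a conserved flux.

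**Proposition 3.1.** *Let $m=\epsilon|k|^2$. Then $\chi(\epsilon)\ge D/(1+\tau)$.*

*Proof.* Fix an integer $H\ge3$ and write $T^+=T_0^+$, $T^-=T_H^-$. Then $\nabla_\parallel T^\pm=\pm\epsilon\Delta T^\pm$. The periodic functions
$$
h=T^--T^+=u^+-u^-,\qquad\mathbf j=\epsilon\nabla(T^++T^-)
$$
satisfy $\nabla_\parallel h+\nabla\cdot\mathbf j=0$. Integration by parts also gives
$$
\langle h,\nabla_\parallel T^+\rangle+\langle\mathbf j,\nabla T^+\rangle=2\epsilon\|\nabla T^+\|^2.
$$

Let $T$ be admissible and set $f=T-T^+$. Since the flow preserves area,
$$
\frac d{dz}\langle h,f\rangle=\langle h,\nabla_\parallel f\rangle+\langle\mathbf j,\nabla f\rangle.
$$
Multiply by $\rho(z)=\min(1,z,H-z)$ and integrate over $[0,H]$:
$$
2\epsilon\int\rho\|\nabla T^+\|^2=\int\rho\big(\langle h,\nabla_\parallel T\rangle+\langle\mathbf j,\nabla T\rangle\big)+\int\rho'\langle h,f\rangle.
$$
As $h$ has zero mean, $|\langle h,f\rangle|\le\|h\|(\|\nabla T\|+\|\nabla T^+\|)$. Put
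$$
X=\int\big(\|h\|^2+\epsilon^{-1}\|\mathbf j\|^2\big),\qquad X'=\int|\rho'|\big(\|h\|^2+\|\nabla T^+\|^2\big).
$$
The Cauchy–Schwarz inequality and minimization over $T$ yield
$$
2\epsilon\int\rho\|\nabla T^+\|^2\le\mathcal E_{[0,H]}^{1/2}\big(X^{1/2}+(X'/\epsilon)^{1/2}\big)+X'. \tag{3.1}
$$

At noninteger $z$, the functions $u^+(z)$ and $u^-(z)$ are independent and centered. By Lemma 2.1(b) and (2.3),
$$
\mathbb EX\le H(4D\tau+2D+4\epsilon),
$$
and $\mathbb EX'$ is bounded uniformly in $H$. By the same results, the expectation of the left side of (3.1), divided by $H$, tends to $2(D+\epsilon)$.

Take expectations in (3.1), apply the Cauchy–Schwarz inequality, and let $H\to\infty$. We obtain
$$
\chi(\epsilon)\ge\frac{4(D+\epsilon)^2}{4D\tau+2D+4\epsilon}\ge\frac D{1+\tau}.\qquad∎
$$

### 3.2 A trial temperature

When $\mathcal A=0$, the trial function below is the average of $v\cdot x$ over a piece of field line of length about $2L$. This is the picture behind [RR]. The operator $\mathcal A$ damps the rare field lines that separate too early.

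**Proposition 3.2.** *For each of the symbols $m$ and every integer $L\ge1$,*
$$
\chi(\epsilon)\le D\big(L^{-1/2}+I_2^{1/2}\big)^2+\epsilon(1+DI_1),
$$
*where*
$$
I_1=\int_0^{L+1}\sum_k|k|^2p_s(k)\,ds,\qquad I_2=\int_0^{L+1}\sum_km(k)^2p_s(k)\,ds.
$$

*Proof.* Let $c_n(z)=L^{-1}\big|[n,n+1]\cap[z-L,z]\big|$. These weights are Lipschitz, sum to one, and vanish for $z\le n$. Define
$$
\bar T^+=\sum_nc_nT_n^+=v\cdot x-\bar u^+.
$$
For $j<z<j+1$, only $c_j$ and $c_{j-L}$ have nonzero derivatives. Hence
$$
\nabla_\parallel\bar T^+=\frac1L\big(u^+_{j-L}-u^+_j\big)+\mathcal A\bar u^+.
$$
By Lemma 2.1(c), the first term has mean square norm at most $2D/L$. The function $\bar u^+$ is a convex combination of $u^+_{j-L},\dots,u_j^+$, so Lemma 2.1(b) gives
$$
\int_j^{j+1}\mathbb E\|\mathcal A\bar u^+\|^2\,dz\le2DI_2,\qquad\int_j^{j+1}\mathbb E\|\nabla\bar u^+\|^2\,dz\le2DI_1.
$$

Define $\bar T^-$ by reflection, and take $T=\frac12(\bar T^++\bar T^-)$, which is admissible. At each noninteger $z$, the plus and minus contributions to $\nabla_\parallel T$ and to $\nabla T-v$ are independent and centered. Therefore
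$$
\int_j^{j+1}\mathbb E\|\nabla_\parallel T\|^2\,dz\le\frac12\Big(\sqrt{2D/L}+\sqrt{2DI_2}\Big)^2,\qquad\int_j^{j+1}\mathbb E\|\nabla T\|^2\,dz\le1+DI_1.
$$
Summing over $j$ completes the proof. ∎

## 4. The formula for white-noise fields

In this section, constants may depend on $\theta$ and $v$ but not on $\epsilon$. We first compare the chain with the linearized flow, using the corrector that underlies the Furstenberg–Khasminskii formula.

**Lemma 4.1.** *We have $\lambda>0$. Moreover, the unkilled chain satisfies*
$$
\big|\log|K_t|-\lambda t-M_t\big|\le C(1+V)\quad\text{for all }t\ge0. \tag{4.1}
$$
*Here $M$ is a martingale with $M_0=0$, bounded jumps and $d\langle M\rangle_t\le C\,dt$, and $V\ge0$ has finite moments of all orders.*

*Proof.* **Step 1: the corrector.** On $\mathbb R^2\setminus\{0\}$, let
$$
\mathcal L_\infty=\tfrac12\sum_lq(\xi,l)(l\cdot\nabla_\xi)^2.
$$
For $F(\xi)=\log|\xi|+\varphi(\xi/|\xi|)$ we have $\mathcal L_\infty F=g+\mathcal G\varphi$. Here $g$ is a smooth function on the unit circle, and $\mathcal G$ is a second order operator on the circle without zeroth order term.

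The leading coefficient of $\mathcal G$ at a unit vector $\xi$ is $\sum_l\theta_l^2|l|^2(a_l\cdot\xi)^4$. It is positive because the support of $\theta$ spans the plane. By the Fredholm alternative, there are a smooth $\varphi$ and a constant $\lambda'$ with $\mathcal L_\infty F=\lambda'$.

**Step 2: identification of $\lambda'$.** The covector $\xi_z=(\nabla\phi_z(x))^{-\mathsf T}\xi_0$ solves
$$
d\xi_z=-i\sum_l\theta_l(a_l\cdot\xi_z)\,l\,e^{il\cdot\phi_z(x)}\,dW_z^l.
$$
The Stratonovich corrections vanish because $a_l\cdot l=0$. So $\xi_z$ has generator $\mathcal L_\infty$, and $F(\xi_z)-\lambda'z$ is a martingale whose bracket grows at a bounded rate. Hence $z^{-1}\log|\xi_z|\to\lambda'$ almost surely, for each $\xi_0\ne0$. Apply this to two basis vectors. Since $|B^{-\mathsf T}|=|B|$ for $B\in SL_2(\mathbb R)$, we get $\lambda'=\lambda$.

**Step 3: the chain.** The rates are even in $l$ and of size $O(|k|^2)$, and the fourth derivatives of $F$ are $O(|k|^{-4})$. Taylor's formula gives
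$$
|\mathcal LF(k)-\lambda|\le C|k|^{-2}.
$$
Also $|F(k+l)-F(k)|\le C/|k|$ whenever $q(k,l)>0$. Thus
$$
M_t=F(K_t)-F(K_0)-\int_0^t\mathcal LF(K_s)\,ds
$$
has the stated properties, and (4.1) holds with $V=\int_0^\infty|K_s|^{-2}\,ds$.

Since $|k|^{-2}\in\ell^2(\mathbb Z_0^2)$, estimate (2.6) gives
$$
\mathbb E|K_s|^{-2}\le Ce^{-\gamma s}
$$
uniformly in the starting point. By the Markov property, $\mathbb EV^n\le n!\,C^n$. Finally, Jensen's inequality gives $\mathbb E\log|K_t|\ge\gamma t/2-C$. Comparing with (4.1), we find $\lambda\ge\gamma/2$. ∎

*Proof of Theorem 1.1.* Take $m=\epsilon|k|^2$. By (2.2),
$$
\frac d{ds}\sum_k|k|^2p_s\le2\Lambda_2\sum_k|k|^2p_s-2\epsilon\sum_k|k|^4p_s.
$$
Integrating and using (2.3), we get
$$
2\epsilon\int_0^t\sum_k|k|^4p_s\,ds\le\frac{\Lambda_2}D+\frac{\Lambda_2}\epsilon\,\mathbb P(\zeta\le t). \tag{4.2}
$$

**Lower bound.** For $t=\infty$, the left side of (4.2) equals $\mathbb E|K_\zeta|^2$. So Jensen's inequality gives
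$$
\mathbb E\log|K_\zeta|\le\tfrac12\log(C/\epsilon).
$$
Since $\mathbb E\zeta<\infty$ and $d\langle M\rangle_t\le C\,dt$, optional stopping gives $\mathbb EM_\zeta=0$. Then (4.1) implies $\tau\le L_\epsilon+C$, and Proposition 3.1 applies.

**Upper bound.** Let $L=\lfloor L_\epsilon-B\sqrt{L_\epsilon\log L_\epsilon}\rfloor$, with $B$ to be chosen, and let $\delta=\mathbb P(\zeta\le L+1)$. With $R=\epsilon^{-1/2}L_\epsilon^{-2}$,
$$
\delta\le\mathbb P\Big(\sup_{t\le L+1}|K_t|\ge R\Big)+2\epsilon R^2(L+1).
$$
The last term is $O(L_\epsilon^{-3})$.

Note that $\log R=\lambda L_\epsilon-2\log L_\epsilon$. By (4.1), for small $\epsilon$ the event on the right forces
$$
\sup_{t\le L+1}M_t+CV\ge\tfrac12\lambda B\sqrt{L_\epsilon\log L_\epsilon}.
$$
Bernstein's inequality for martingales with bounded jumps gives $\mathbb P(\sup_{s\le t}M_s\ge y)\le\exp(-cy^2/(t+y))$. Choosing $B$ large and using the moments of $V$, we obtain $\delta\le CL_\epsilon^{-2}$.

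Now $\epsilon I_1=\delta/2$ by (2.3), and $I_2\le C(\epsilon+\delta)$ by (4.2). Proposition 3.2 gives
$$
\chi(\epsilon)\le\frac DL\big(1+CL^{-1/2}\big),
$$
which implies the claim. ∎

## 5. Turbulent fields

In this section, constants depend only on $\alpha$ and $A$. Under (1.5),
$$
D\asymp1,\qquad\gamma\ge c,\qquad\Lambda_2\asymp N^{2-2\alpha},\qquad w(k)\asymp\min(|k|,N)^{2-2\alpha}.
$$
If $\alpha>1/2$, we also have $\Lambda_1\le C$.

*Proof of Theorem 1.2.* **Step 1: an $\ell^p$ estimate.** Let $m=\epsilon|k|^2$ and $G=\int_0^\infty p_s\,ds$. Then
$$
-\mathcal LG+2\epsilon|k|^2G=p_0,\qquad2\epsilon\sum_k|k|^2G(k)=1,\qquad\tau=\sum_kG(k).
$$
By (2.6), $\|G\|_{\ell^\infty}\le1/\gamma$.

For $1<p\le2$, multiply the equation by $G^{p-1}$ and sum by parts. This is justified because $\sum|k|^2G<\infty$. Use the elementary inequality
$$
(x-y)(x^{p-1}-y^{p-1})\ge\frac{4(p-1)}{p^2}\big(x^{p/2}-y^{p/2}\big)^2,\qquad x,y\ge0,
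$$
and apply (2.5) to $G^{p/2}$. We obtain
$$
\sum_kw(k)G(k)^p\le\frac C{p-1}\sum_kp_0(k)G(k)^{p-1}\le\frac C{p-1}. \tag{5.1}
$$

**Step 2: the lower bound.** We split the sum $\tau=\sum_k G(k)$ into three ranges.

For $|k|\le N$, take $p=1+(1-\alpha)/2$. Then $w^{-1/(p-1)}\le C|k|^{-4}$ is summable, so Hölder's inequality and (5.1) give $\sum_{|k|\le N}G\le C$.

For $|k|>\epsilon^{-1/2}$, the identity $2\epsilon\sum|k|^2G=1$ bounds the sum by $1/2$.

The remaining range contains at most $C/\epsilon$ points, and $w\ge c\Lambda_2$ on it. Take $p=1+1/\log(e/\epsilon)$, so that $(C/\epsilon)^{1-1/p}\le C$. Then
$$
\sum_{N<|k|\le\epsilon^{-1/2}}G(k)\le C\Big(\frac{\log(e/\epsilon)}{\Lambda_2}\Big)^{1/p}\le C\Big(1+\frac{\log(1/\epsilon)}{\Lambda_2}\Big).
$$
Proposition 3.1 now gives the lower bound, for every $\alpha\in(0,1)$.

**Step 3: the upper bound when $\log(1/\epsilon)\le8\Lambda_2$.** Take $m=2\Lambda_1|k|$ and $L=1$. By (2.2),
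$$
\frac d{ds}\sum_k|k|p_s\le-2\Lambda_1\sum_k|k|^2p_s.
$$
Hence $I_1\le1/(2D)$ and $I_2=4\Lambda_1^2I_1\le C$. Proposition 3.2 gives $\chi(\epsilon)\le C$, which is the required bound in this range.

**Step 4: the upper bound when $\log(1/\epsilon)>8\Lambda_2$.** Take $m=0$ and $L=\lfloor\log(1/\epsilon)/(8\Lambda_2)\rfloor\ge1$. Then $I_2=0$, and (2.2) gives
$$
I_1\le\frac{e^{2\Lambda_2(L+1)}}{2D}\le\frac{\epsilon^{-1/2}}{2D}.
$$
By Proposition 3.2,
$$
\chi(\epsilon)\le\frac DL+2\sqrt\epsilon\le\frac{C\Lambda_2}{\log(1/\epsilon)}.\qquad∎
$$

## 6. Fields with a finite correlation length

Let $b$ be as in Theorem 1.3, and put $\Phi_n=\phi_n\circ\phi_{n-1}^{-1}$. These maps are independent, identically distributed and uniformly bi-Lipschitz, and $\Phi_n-\mathrm{id}$ has zero spatial mean. By translation invariance, $\nabla\phi_n(0)$ is a product of independent copies of $\nabla\Phi_1(0)$. Also $D>0$, since otherwise the line $v^\perp$ would be invariant.

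We use the following theorem of Furstenberg and Kifer [FK]. If a compactly supported law on $SL_2(\mathbb R)$ has no invariant line, then the products $S_n$ of independent samples satisfy $n^{-1}\log|S_n\xi|\to\lambda$ almost surely, for every $\xi\ne0$.

It follows that every stationary measure on the projective line has mean logarithmic expansion $\lambda$. Limit points of Cesàro averages of the laws of the directions are stationary. Hence $n^{-1}\mathbb E\log|S_n\xi|\to\lambda$ uniformly over unit vectors $\xi$. In $SL_2(\mathbb R)$, the matrix $B^{-\mathsf T}$ is the conjugate of $B$ by a fixed rotation. Therefore
$$
\frac1n\,\mathbb E\log\big|(\nabla\phi_n(0))^{-\mathsf T}\xi\big|\to\lambda\quad\text{uniformly for }|\xi|=1. \tag{6.1}
$$
The inverse maps $\Phi_n^{-1}$ satisfy the same hypotheses, with the same $D$ and $\lambda$. So all estimates below hold in both directions of $z$.

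*Proof of Theorem 1.3.* **Step 1: reduction to kicks.** Replace $\phi_z$ by $\phi_{\lfloor z\rfloor}$ in Section 2.1, and call the resulting conductivity $\chi^\flat$. In field-line coordinates, the admissible class and the parallel energy are unchanged. The perpendicular energy changes by a bounded factor. Hence
$$
\chi^\flat(\epsilon/C)\le\chi(\epsilon)\le\chi^\flat(C\epsilon),
$$
and it suffices to prove the theorem for $\chi^\flat$.

**Step 2: the spectral chain.** Take $m=\epsilon|k|^2$. Equation (2.1) is now the heat equation between integers. At an integer $n$ it prescribes the kick
$$
u\mapsto u\circ\Phi_n^{-1}+g_n,\qquad g_n=v\cdot(x-\Phi_n^{-1}(x)).
$$
We start $u_n^+$ just after the kick at $n$.

The law of $u$ is translation invariant, so its Fourier coefficients are centered and uncorrelated. They are also independent of the next map. Thus a kick changes the spectrum $Y$ into $YP+2Dp_0$, where
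$$
P(k,k')=\mathbb E\big|\langle e_k\circ\Phi_1^{-1},e_{k'}\rangle\big|^2,\qquad p_0(k)=\frac{\mathbb E|\hat g_1(k)|^2}{2D}.
$$
Here $P$ is a stochastic matrix on $\mathbb Z_0^2$, and $p_0$ is a probability with finite second moment. The Fourier coefficients of $e_k\circ\phi_n^{-1}$ are uncorrelated as well, so
$$
P^n(k,k')=\mathbb E\big|\langle e_k\circ\phi_n^{-1},e_{k'}\rangle\big|^2.
$$

Let $K_s$ jump according to $P$ at integer times, and kill it at rate $2\epsilon|K_s|^2$. Then
$$
\mathbb E|\hat u_n^+(z,k)|^2=2D\sum_{n<i\le z}p_{z-i}(k).
$$
This gives Lemma 2.1(b). Parts (a) and (c), and (2.3), follow as before. So Propositions 3.1 and 3.2 apply to $\chi^\flat$.

**Step 3: growth of the chain.** Composition with $\Phi_1^{\pm1}$ is uniformly bounded on $H^1$, and by duality on $H^{-1}$. Hence, for the chain started at $k$,
$$
\mathbb E_k|K_1|^{\pm2}\le C|k|^{\pm2}. \tag{6.2}
$$

Fix $r\in\mathbb N$, and let $|k|\to\infty$ with $k/|k|\to\xi$. Then
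$$
\mathbb E_ke^{iy\cdot K_r/|k|}=\mathbb E\int_{\mathbb T^2}e^{ik\cdot(\phi_r^{-1}(x+y/|k|)-\phi_r^{-1}(x))}\,dx\longrightarrow\mathbb E\,e^{iy\cdot(\nabla\phi_r(0))^{-\mathsf T}\xi}.
$$
Let $0<\eta<\lambda/4$; from now on constants may depend on $\eta$. By this convergence in law, (6.1), and the uniform integrability given by (6.2), we can choose $r$ and then $R$ so that
$$
\big|\mathbb E_k\log(|K_r|/|k|)-\lambda r\big|\le\eta r\quad\text{for }|k|\ge R. \tag{6.3}
$$

Let $V$ be the number of $i\ge0$ with $|K_{ir}|<R$. We claim that $V$ has an exponential tail. By (6.2) and (6.3), there is a small $a>0$ with $\mathbb E_k|K_r|^{-a}\le|k|^{-a}$ for $|k|\ge R$. So from $|k|\ge2R$, the chain $(K_{ir})_i$ returns to $\{|k|<R\}$ with probability at most $2^{-a}$.

From each of the finitely many points with $|k|<R$, it reaches $\{|k|\ge2R\}$ with positive probability. Indeed, by (6.1),
$$
\mathbb E_k|K_{ir}|^2=\mathbb E\big|(\nabla\phi_{ir}(0))^{-\mathsf T}k\big|^2\to\infty.
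$$
The claim follows from the Markov property.

Doob's decomposition now gives
$$
\big|\log|K_{ir}|-\log|K_0|-\lambda ri-M_i\big|\le\eta ri+CV, \tag{6.4}
$$
where $M$ is a martingale. By (6.2) and Burkholder's inequality, $\mathbb E\max_{j\le i}|M_j|^4\le Ci^2$.

**Step 4: the lower bound.** Suppose that $(\lambda-4\eta)ri\ge\lambda L_\epsilon$. By (6.4),
$$
\mathbb P\big(\log|K_{ir}|\le\lambda L_\epsilon+\eta ri\big)\le\mathbb P\big(M_i-CV\le-2\eta ri\big)\le Ci^{-2}.
$$
Outside this event, the killing rate during $[ir,ir+1)$ is at least $2e^{2\eta ri}$. Hence $\mathbb P(\zeta>ir+1)\le Ci^{-2}$, and so
$$
\tau\le\frac{\lambda L_\epsilon}{\lambda-4\eta}+C.
$$
Proposition 3.1 gives $\liminf_{\epsilon\to0}L_\epsilon\chi^\flat(\epsilon)\ge D(\lambda-4\eta)/\lambda$.

**Step 5: the upper bound.** Let $L=\lfloor\lambda L_\epsilon/(\lambda+4\eta)\rfloor$. Outside an event of probability at most $CL^{-2}$, the following two statements hold:

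- $\log|K_0|+\max_{ir\le L+1}M_i+CV\le\eta L$;
- within each block of length $r$ up to time $L+1$, $\log|K|$ exceeds its value at the start of the block by at most $\eta L$.

The second statement follows from (6.2) and a union bound. When both hold, (6.4) gives $\epsilon|K_t|^2\le Ce^{-2\eta L}$ for $t\le L+1$. Therefore
$$
2\epsilon I_1=\mathbb P(\zeta\le L+1)\le CL^{-2}.
$$

To bound $I_2$, let $y(s)=\sum_k|k|^2p_s(k)$. Between kicks, $y'=-2\epsilon\sum_k|k|^4p_s$. For $i\ge1$, (6.2) gives
$$
y(i)\le Cy(i-)\le C\int_{i-1}^iy(s)\,ds.
$$
Hence
$$
I_2\le\frac\epsilon2\sum_{i=0}^Ly(i)\le C\epsilon(1+I_1)\le CL^{-2}.
$$
Proposition 3.2 gives $\limsup_{\epsilon\to0}L_\epsilon\chi^\flat(\epsilon)\le D(\lambda+4\eta)/\lambda$. Letting $\eta\to0$ completes the proof. ∎
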